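# Local well-posedness of the Einstein–Euler equations with a physical vacuum boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence, uniqueness and continuous dependence for a self-gravitating relativistic gas surrounded by vacuum, when the squared sound speed vanishes like the distance to the free boundary. No symmetry, smallness or irrotationality is assumed, and every adiabatic exponent $\gamma>1$ is allowed. We work in wave coordinates, with data that are conormal to the boundary and satisfy the compatibility conditions necessary in that class. We also construct compatible solutions of the constraint equations, including any number of stars of arbitrary shape.

## 1. Introduction

A gaseous star in general relativity solves

$$\mathrm{Ric}-\tfrac12Rg=8\pi\mathbf T,\qquad \mathbf T=(\rho+p)u\otimes u+pg,\qquad \nabla_\mu(nu^\mu)=0, \tag{1.1}$$

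with $\mathbf T=0$ outside a moving domain. The *physical vacuum* condition says that the squared sound speed is comparable to the distance to the boundary. Static stars behave this way, and the condition lets pressure accelerate the surface. Local well-posedness of (1.1) with such a boundary is Problem F in Disconzi's survey [2].

**Previous results.**

- In Minkowski space, without gravity, Jang–LeFloch–Masmoudi [4] and Hadžić–Shkoller–Speck [5] proved a priori estimates. Li–Mai–Marcati [1] treated cylindrical symmetry and the non-relativistic limit. Disconzi–Ifrim–Tataru [3] proved well-posedness without symmetry.
- With gravity, Rendall [6] and Brauer–Karp [7] constructed gaseous bodies whose surface is in free fall. This excludes the physical vacuum.
- With gravity and a physical vacuum, Makino [8] constructed spherically symmetric motions near an equilibrium. Disconzi and Speck have announced further work in spherical symmetry [9].
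- Without symmetry, the coupled problem has been solved under compatibility conditions for elastic bodies [12] and for liquids (Miao–Shahshahani [10], Hao–Huo–Miao [11]). There the density is positive at the boundary and the equations do not degenerate.

**What is new.** Theorem 1 is, to my knowledge, the first well-posedness theorem for (1.1) with a physical vacuum and no symmetry. Theorem 2 shows that its compatibility conditions can be met together with the constraints. I do not treat data of finite regularity or incompatible data.

**Method.** The starting point is the scheme of [1], which builds on [13, 14]. One integrates particle conservation in Lagrangian coordinates and proves energy estimates for derivatives that respect the vacuum weight. Normal derivatives are then recovered from a degenerate ODE in the normal variable, while the other velocity components are integrated in time.

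We apply this scheme to the linearized Einstein–Euler system and conclude by the Nash–Moser theorem, as was done for other free boundaries in [8, 16, 18, 19]. We use Alinhac's good unknown [15] and the symmetric form of Lagrangian perturbations [16, 20]. Two further points make the argument work.

1. The singular source created by displacing the boundary is a divergence. This closes the coupled energy estimate for every $\gamma>1$.
2. A modification of the Euler operator, with the same zeros, makes the linearization invertible in spaces with only two normal derivatives. This is needed because the density is in general not smooth up to the boundary.

## 2. Setting and results

### Equation of state

Fix $\alpha=1/(\gamma-1)>0$ and a smooth function $\Theta$ on an open interval containing $0$, with $\Theta(0)=0$ and $\Theta'>0$. Let $m>0$ be constant along flow lines, and set

$$s=n^{1/\alpha},\quad \theta=\Theta(s),\quad dp=n\,d\theta,\quad f=m+\theta,\quad \rho+p=nf,\quad c=n\frac{d\theta}{dn},$$

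with $p=0$ at $n=0$. The squared sound speed is $c/f$. Both $c$ and $p/n$ are smooth functions of $s$ with a simple zero at $0$.

The choice $\Theta(s)=s$ gives the ideal gas, with rest-mass density $mn$ and entropy encoded by $m$. The choice $m=1$, $\Theta=(1-s)^{-\alpha-1}-1$ gives the law $p=\rho^\gamma$ of [1, 3].

### Spaces

Let $\Sigma$ be a flat 3-torus; data on $\mathbb R^3$ are reduced to this case below. Let $\Omega\subset\Sigma$ be open with smooth boundary. Let $x$ be a smooth defining function, positive in $\Omega$ and equal to the signed distance near $\partial\Omega$. In a collar of $\partial\Omega$ we use coordinates $(y^\tau,x)$, $\tau=1,2$.

The letter $Z$ denotes $\partial_t$ or one of finitely many smooth vector fields on $\Sigma$ generating those tangent to $\partial\Omega$. In the collar these amount to $\partial_t,\partial_\tau,x\partial_x$. For $D=\Omega$ or $\Sigma$ and $j=0,1,2$, put

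$$\mathcal A^j(D)=\{v: Z^Iv\in W^{j,\infty}((0,T)\times D)\text{ for all }I\},$$

graded by the norms $|v|_l$ that involve $|I|\le l$. We use the same notation for time-independent functions. The subspace $\mathcal A^j_0$ consists of *flat* functions, meaning those that vanish to infinite order at $t=0$.

### Equations

Fix time-independent $w,m$ with $w/x\in\mathcal A^1(\Omega)$ and $m\in\mathcal A^2(\Omega)$, where $w/x$ and $m$ have positive lower bounds. Put $\sigma=w^\alpha$ in $\Omega$ and $\sigma=0$ outside.

A *configuration* is a map $\eta(t,\cdot):\Sigma\to\Sigma$ and a symmetric $4\times4$ matrix $G$, with $\eta-y,\ G\in\mathcal A^2(\Sigma)$. Set

$$X=(t,\eta),\qquad g=G\circ X^{-1},\qquad \hat g=X^*g.$$

On $\Omega$, $\eta$ is the fluid flow. Outside it is only a parametrization. Indices $\mu,\nu,\lambda,\kappa$ (spacetime) and $a,b$ (space) refer to the target coordinates. Indices $A,B$ and $i,j$ refer to $(t,y)$. Define

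$$N=\sqrt{-\hat g_{00}},\quad U_\mu=\frac{G_{\mu\nu}\partial_tX^\nu}{N},\quad u_i=\frac{\hat g_{0i}}N=U_a\partial_i\eta^a,\quad n=\frac{\sigma N}{\sqrt{-\det\hat g}}. \tag{2.1}$$

The last formula solves particle conservation. The configuration is *admissible* if

- $\det D\eta>0$, $\hat g_{00}<0$ and $(\hat g_{ij})>0$ on $[0,T]\times\Sigma$;
- $s$ lies in the domain of $\Theta$, and $c<f$, on $[0,T]\times\overline\Omega$.

Then $X$ is a diffeomorphism and $c/f\simeq x$, which is the physical vacuum condition.

In the gas, $\nabla^\mu\mathbf T_{\mu\nu}=n\big(u^\mu\nabla_\mu(fu_\nu)+\partial_\nu\theta\big)$. Its component along the velocity vanishes because $m$ is transported. With $u=u_i\,dy^i$ and $d$ the spatial differential, the remaining Euler equations are

$$E:=\partial_t(fu)+f\,dN+N\,d\theta=0\quad\text{in }\Omega. \tag{2.2}$$

Let $H^\mu=g^{\lambda\kappa}\Gamma^\mu_{\lambda\kappa}$. The reduced Einstein equations

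$$\mathrm{Ric}_{\mu\nu}-\nabla_{(\mu}H_{\nu)}=8\pi\big(\mathbf T_{\mu\nu}-\tfrac12g_{\mu\nu}\operatorname{tr}\mathbf T\big)$$

take the form

$$W:=\big(\partial_\lambda(g^{\lambda\kappa}\partial_\kappa g)+Q(g,\partial g)\big)\circ X+\frac{\sigma S}{\det D\eta}=0\quad\text{in }\Sigma. \tag{2.3}$$

Here $Q$ is smooth, and

$$S=\frac{16\pi N}{\sqrt{-\det G}}\Big(fU\otimes U+\big(\tfrac f2-\tfrac pn\big)G\Big)$$

is a smooth function of $(G,\eta_t,s,m)$.

### Compatibility

The Cauchy data are $w,m$ and $(\eta,\eta_t,G,G_t)|_{t=0}$. A *formal solution* is the Taylor series at $t=0$ of an admissible configuration for which $E$ and $W$ are flat. Data are *compatible* if they come from a formal solution. This is clearly necessary for a solution in our class.

The condition is explicit. Equation (2.2) can be solved for $\eta_{tt}$ in $\Omega$, because the matrix $\Lambda$ in (4.1) is positive. Equation (2.3) can be solved for $G_{tt}$. So all time derivatives at $t=0$ are determined recursively, once those of $\eta$ are extended outside $\Omega$. By Borel's lemma, compatibility means that they all lie in $\mathcal A^2$. This concerns only the germ of the data at $\partial\Omega$.

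**Theorem 1.** Let $\alpha>0$.

**(a) Existence.** Every formal solution is the Taylor series of an admissible solution of (2.2)–(2.3) on some interval $[0,T]$, $T>0$.

**(b) Uniqueness.** Consider two admissible solutions on $[0,T]$ with the same $w,m$ and the same initial values of $(\eta,\eta_t)|_\Omega$ and $(g,\partial_tg)$. They have the same $\eta|_\Omega$ and the same $g$.

**(c) Continuous dependence.** Let an admissible solution on $[0,T]$ be given. Suppose that $(w_l,m_l)$ and corresponding formal solutions converge to its own, coefficient by coefficient in $\mathcal A^2$. For large $l$ these are the Taylor series of solutions on $[0,T]$ that converge to the given one in $\mathcal A^2$.

**(d) Einstein's equations.** If the constraints and $H=0$ hold initially on an open set $O$, then (1.1) holds in the domain of dependence of $O$. The free boundary is a smooth timelike hypersurface, and $g$ is $C^{1,1}$ and smooth away from it.

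For data on $\mathbb R^3$ with $\Omega$ bounded, change the metric data to Minkowski data outside a large ball $O$ and periodize. Apply Theorem 1, and patch with the classical vacuum development of the original exterior data in the same wave coordinates. The two agree on the overlap by finite speed of propagation. Thus asymptotically flat data are included.

For geometric data $(\bar g,\bar k,n,m,v)$, where $v$ is the velocity seen by the normal observer, the constraints are

$$\mathcal C(\bar g,\bar k):=\Big(\frac{R(\bar g)-|\bar k|^2+(\operatorname{tr}\bar k)^2}{16\pi},\frac{\operatorname{div}\bar k-d\operatorname{tr}\bar k}{8\pi}\Big)=\Big(\frac{nf}{1-|v|^2}-p,\frac{nfv^\flat}{1-|v|^2}\Big). \tag{2.4}$$

**Theorem 2.** Let data satisfy (2.4) on an open set $O\supset\overline\Omega$ and be smooth off $\partial\Omega$. Assume that $s/x\in\mathcal A^1(\Omega)$ and $m,v\in\mathcal A^2(\Omega)$, with $s/x>0$, $m>0$, $|v|<1$ and $c<f$ on $\overline\Omega$. Assume also that, near $\partial\Omega$,

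$$\bar g\in C^\infty+x_+^{\alpha+2}\mathcal A^0,\qquad \bar k\in C^\infty+x_+^{\alpha+1}\mathcal A^0. \tag{2.5}$$

For every small $\varepsilon>0$ the data can be changed inside $\{0<x<\varepsilon\}$ so that they still satisfy (2.4) and, for a suitable lapse and shift, are compatible with $H|_{t=0}=0$. The changes in $\bar g,\partial\bar g,\bar k,s/x,m,v$ are uniformly $O(\varepsilon)$.

**Example.** Let $\Omega\subset\mathbb R^3$ be any smooth bounded open set. Let $\varrho=x_+^\alpha\varrho_0$ with $\varrho_0$ smooth, positive and small, and put $\phi=1+\frac12|y|^{-1}*\varrho$. Then $\bar g=\phi^4\delta$, $\bar k=0$, $v=0$, $m=1$, $\rho=\phi^{-5}\varrho$ solves (2.4). To check (2.5), solve $\Delta\phi=-2\pi\varrho$ formally in the powers $x_+^{\alpha+2+j}$ and take a Borel sum. The remainder is smooth by elliptic regularity.

## 3. Tools

We use Hamilton's terminology and the following theorem [17, Theorems II.3.1.1 and III.1.1.1].

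**Nash–Moser theorem.** Let $\Psi$ be a smooth tame map from an open subset of a tame Fréchet space to a tame Fréchet space. Suppose that every $D\Psi(z)$ is bijective, and that $(z,F)\mapsto D\Psi(z)^{-1}F$ is continuous and tame. Then $\Psi$ is locally invertible, with smooth tame local inverses.

For a linear problem with source $F$ and background $\mathbf b=(\eta,G,w,m)$, a *tame bound* means

$$|v|_l\le C_l\big(|F|_{l+r}+|\mathbf b|_{l+r}|F|_r\big)$$

with $r$ independent of $l$. The constants are uniform when a fixed norm of $\mathbf b$ is bounded and the positivity and admissibility conditions hold uniformly. Such bounds imply continuity of the inverse, by the resolvent identity.

In the coordinate $\log x$, the space $\mathcal A^0(\Omega)$ consists of the functions with all derivatives bounded on a manifold with cylindrical ends. The usual interpolation and Moser inequalities therefore hold. We need the following facts; the operations in (F1)–(F4) all obey tame bounds.

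**(F1)** Products and compositions with smooth functions are smooth tame maps on $\mathcal A^j$. Boundary traces of $\mathcal A^1$ functions are smooth. Moreover, $x\mathcal A^j(\Omega)$ is the subspace of $\mathcal A^{j+1}(\Omega)$ with zero trace, since for such functions $v/x=\int_0^1(\partial_xv)(\lambda x)\,d\lambda$.

**(F2)** The Hardy operator

$$v\mapsto x^{-\alpha-1}\int_0^xr^\alpha v(r)\,dr=\int_0^1\lambda^\alpha v(\lambda x)\,d\lambda$$

preserves $\mathcal A^j$ in the collar.

**(F3)** A linear ODE in $t$, solved for its highest derivative, with coefficients and source in $\mathcal A^j$ and zero data, has its solution in $\mathcal A^j$. To see this, differentiate the ODE and use Gronwall's inequality and interpolation. Sources in $x^\beta\mathcal A^0$ likewise give solutions in $x^\beta\mathcal A^0$.

**(F4)** If $Z^Iv\in L^\infty_tL^2(|x|^\beta dy)$ for all $I$, then $v\in|x|^{-(\beta+1)/2}\mathcal A^0$. This is Sobolev's inequality in the coordinate $\log|x|$.

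**(F5)** A diffeomorphism of class $\mathcal A^2$ maps the boundary to a smooth hypersurface. It identifies $\mathcal A^j$, $j\le2$, with the corresponding space for that hypersurface. Indeed, smooth fields tangent to the image pull back to tangent fields with $\mathcal A^1$ coefficients. By (F1), the two frames of the form $(\partial_t,\partial_\tau,x\partial_x)$ are then related by a matrix in $\mathcal A^0$ with bounded inverse.

Define a space of spatial one-forms by

$$\mathcal F=\{F\in\mathcal A^1(\Omega): F_\tau\in\mathcal A^2\text{ in the collar}\},$$

and let $\mathcal F_0$ be its flat elements.

**(F6)** The spaces $\mathcal A^j_0(D)$ and $\mathcal F_0$ are tame. Taylor expansion in $x$ splits $\mathcal A^j$ into $j$ smooth boundary traces and $x^j\mathcal A^0$. Partitions of unity and the coordinate $\log|x|$ then reduce the claim to flat functions in $C_b^\infty([0,T]\times\mathbb R^d)$.

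These form a tame direct summand of $C_b^\infty(\mathbb R^{1+d})$. The inclusion extends by zero to $t<0$ and by Seeley's operator to $t>T$. A left inverse subtracts the Seeley extension of $v|_{t\le0}$ and restricts. Finally, Littlewood–Paley decomposition makes $C_b^\infty$ a tame direct summand of the exponentially decreasing sequences in $L^\infty$.

## 4. Two forms of the linearized equations

Fix an admissible configuration. We write $[v_1,v_2,\dots]_j$ for a linear combination of the $v$'s with coefficients in $\mathcal A^j$ that depend tamely on the background. Put

$$J=(D\eta)^{-1},\qquad K_a=(\partial_ag)\circ X,\qquad \mathfrak g^{AB}=(\det D\eta)\,\hat g^{AB},\qquad \Pi_{ij}=\hat g_{ij}+u_iu_j.$$

These lie in $\mathcal A^1$, and $\partial_iG=K_a\partial_i\eta^a$. The functions $s/x$, $c/x$ and $n/x^\alpha$ are positive elements of $\mathcal A^1$. Hence $\theta,f\in\mathcal A^2$, and also $N,U\in\mathcal A^2$. Admissibility gives $\mathfrak g^{00}<0$, $(\mathfrak g^{ij})>0$ and

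$$\Lambda_{ij}:=\frac{f\Pi_{ij}-cu_iu_j}{N}=\frac{f\hat g_{ij}+(f-c)u_iu_j}{N}>0. \tag{4.1}$$

Differentiating $N^2=-G(\partial_tX,\partial_tX)$ turns (2.2) into

$$E_i=V_a\partial_i\eta^a-\ell\cdot\partial_iG+N\partial_i\theta,\qquad V_a=\partial_t(fU_a),\quad \ell=\frac f{2N}\partial_tX\otimes\partial_tX. \tag{4.2}$$

Since $V,\ell\in\mathcal A^2$, we have $E\in\mathcal F$. By (F1), $E\in\mathcal F$ and $W\in\mathcal A^0(\Sigma)$ are smooth tame functions of the background.

### The modified Euler operator

Write $E=\mathcal E_a\,d\eta^a$, so that $\mathcal E\in\mathcal A^1$. Let $Pv$ be the boundary trace of $v$, extended independently of $x$ and cut off in the collar. It acts on Cartesian components. For $v\in\mathcal A^1$, the function $Pv$ is smooth and $v-Pv\in x\mathcal A^0$. Define

$$M_\eta F=F-P(J^i_aF_i)\,d(\eta^a-y^a).$$

On the boundary, $M_\eta$ sends $F'_a\,d\eta^a$ to $F'_a\,dy^a$. It follows that $M_\eta$ is a tame automorphism of $\mathcal F$ and of $\mathcal F_0$, with inverse $F\mapsto F+(PF_a)\,d(\eta^a-y^a)$. We shall solve $M_\eta E=0$.

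For a variation $(\zeta,k)=(\delta\eta,\delta G)$, put

$$L(\zeta,k)=\delta E-(P\mathcal E_a)\,d\zeta^a=\delta\mathcal E_a\,d\eta^a+(\mathcal E_a-P\mathcal E_a)\,d\zeta^a.$$

For $\mathcal A^2$ variations the last term has zero trace. Therefore

$$\delta(M_\eta E)=M_\eta L(\zeta,k). \tag{4.3}$$

### The energy form

Introduce

$$\xi=J\zeta,\qquad h=k-K_a\zeta^a,\qquad q=\sigma^{-1}\partial_i(\sigma\xi^i).$$

Thus $h=(\delta g)\circ X$. Below, $\partial h$ includes $\partial_th$.

**Lemma 3.** For variations smooth in the open set $\Omega$,

$$\begin{aligned}L(\zeta,k)&=\partial_t(\Lambda\xi_t-cq\,u)-d\psi+[\xi,\xi_t,h,\partial h]_0,\\ \psi&=cNq+c\,u\cdot\xi_t-(\mathcal E-P\mathcal E)\cdot\zeta.\end{aligned} \tag{4.4}$$

If $(\zeta,k)$ is tangent to a smooth curve of admissible configurations with $W=0$, then, in distributions on $(0,T)\times\Sigma$,

$$-\partial_A(\mathfrak g^{AB}\partial_Bh)+\partial_i(\sigma S\xi^i)=[h,\partial h]_0+\sigma[\xi,\xi_t,xq]_0. \tag{4.5}$$

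If the background satisfies $W=0$, then inside $\Omega$ equation (4.5) is equivalent to $\delta W=0$ for every smooth variation.

*Proof.* The variation of $\hat g$ is $X^*\delta g$ plus the spacetime Lie derivative of $\hat g$ along $\xi^i\partial_i$. Let $\mathcal L$ denote the spatial Lie derivative and put $\vartheta=q+u\cdot\xi_t/N$. From (2.1),

$$\begin{aligned}
\delta N&=\xi\cdot\partial N-u\cdot\xi_t+[h]_1,\\
\delta u&=\mathcal L_\xi u+N^{-1}\Pi\xi_t+[h]_1,\\
\delta\theta&=\xi\cdot\partial\theta-c\vartheta+[h]_1.
\end{aligned}$$

Substitution in $E=\partial_t(fu)+m\,dN+d(\theta N)$ gives

$$\begin{aligned}\delta E={}&\mathcal L_\xi E+\partial_t\big(\tfrac fN\Pi\xi_t-c\vartheta u\big)-d(cN\vartheta)\\
&+\mathcal L_{\xi_t}(fu)-m\,d(u\cdot\xi_t)-d(\theta\,u\cdot\xi_t)\\
&-\partial_t\big((\xi\cdot\partial m)u\big)-(\xi\cdot\partial m)\,dN+[h,\partial h]_0.\end{aligned}$$

By Cartan's formula, the second line equals $\iota_{\xi_t}d(fu)+(u\cdot\xi_t)\,dm=[\xi_t]_0$. Likewise

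$$\mathcal L_\xi E-P\mathcal E\cdot d\zeta=d\big((\mathcal E-P\mathcal E)\cdot\zeta\big)+[\xi]_0.$$

This proves (4.4).

For (4.5), test (2.3) against a fixed smooth function $\varphi$ of the target coordinates:

$$\int\big(-g^{\lambda\kappa}\partial_\kappa g\cdot\partial_\lambda\varphi+Q\cdot\varphi\big)\,dX+\int\sigma S\cdot(\varphi\circ X)\,dt\,dy=0.$$

Along the curve, $g$ is jointly $C^{1,1}$ in position and parameter, and smooth off the moving boundary. So we may differentiate by dominated convergence.

The first integral gives the wave operator on $h$, plus $[h,\partial h]_0$, because $(\partial^2g)\circ X\in\mathcal A^0$. The second gives

$$\int\sigma\big(\delta S\cdot\varphi\circ X+S\cdot\xi^i\partial_i(\varphi\circ X)\big),\qquad \delta S=[h,\xi,\xi_t,xq]_0.$$

This is (4.5). Inside $\Omega$ the same computation is pointwise. There the variations of $W$ at fixed $y$ and at fixed target point differ by $\xi\cdot\partial W=0$. ∎

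### The normal form

In the collar, define $\omega$ and $Y$ by

$$\partial_x\zeta=\omega^x\partial_x\eta+\omega^\tau\partial_\tau\eta,\qquad Y=\partial_xk-K_a\partial_x\zeta^a=\partial_xh+\zeta^a\partial_xK_a.$$

A *remainder* $\mathcal R$ is a finite sum of terms $[Z^I\zeta,Z^Ik]_1$ and $x[Z^I\partial_x\zeta]_0$. By (F1), if $\zeta$ and $k$ lie in one of the spaces $\mathcal A^0$, $\mathcal A^1$, $x^\beta\mathcal A^0$, then so does $\mathcal R$.

**Lemma 4.** For $x>0$ in the collar,

$$\delta W=\hat g^{xx}\partial_xY+[Z^{\le1}\partial^{\le1}(\zeta,k)]_0, \tag{4.6}$$

$$L_x=-\frac Nn\,\partial_x(nc\,\omega^x)-\ell\cdot Y+\mathcal R, \tag{4.7}$$

$$\partial_xL_\tau=\frac fN\Pi_{\tau\tau'}\partial_t^2\omega^{\tau'}+[\omega^{\tau'},\partial_t\omega^{\tau'}]_1+[Z^{\le2}(\omega^x,Y)]_1+\mathcal R. \tag{4.8}$$

*Proof.* The second-order part of $W$ is $\hat g^{AB}(\partial_A\partial_BG-K_a\partial_A\partial_B\eta^a)$. This gives (4.6).

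From (4.2),

$$L_i=(V-P\mathcal E)\cdot\partial_i\zeta-\ell\cdot\partial_ik+N\partial_i\delta\theta+\delta V\cdot\partial_i\eta-\delta\ell\cdot\partial_iG+\delta N\,\partial_i\theta. \tag{4.9}$$

Here $\delta N$ and $\delta\ell$ have the form $[\zeta_t,k,\delta\theta]_2$, and

$$\delta V_a=\partial_t\Big(\frac fN(G_{ab}+U_aU_b)\zeta^b_t+[k,\delta\theta]_2\Big),\qquad \delta\theta=-c\,\omega^x+x[\zeta_t,\partial_\tau\zeta,k]_1.$$

In particular,

$$\delta\theta=[Z^{\le1}(\zeta,k)]_1,\qquad \partial_x\delta\theta=-\partial_x(c\,\omega^x)+\mathcal R=[Z^{\le1}\omega^x]_1+\mathcal R.$$

Formula (4.2) also shows that

$$V_a-P\mathcal E_a-\ell\cdot K_a+N(\partial_x\theta)J^x_a\in x\mathcal A^0, \tag{4.10}$$

because $\mathcal E-P\mathcal E$ and $\partial_\tau\theta$ belong to $x\mathcal A^0$.

Take $i=x$ in (4.9) and substitute $\partial_xk=Y+K\cdot\partial_x\zeta$. The last three terms are remainders. By (4.10), the first three equal

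$$-N\big((\partial_x\theta)\omega^x+\partial_x(c\,\omega^x)\big)-\ell\cdot Y+\mathcal R.$$

Since $\partial_x\theta=c\,\partial_xn/n$, this is (4.7).

Now take $i=\tau$ and apply $\partial_x$. Regarded as an expression in $(\zeta,k,\delta\theta)$, $L_\tau$ has coefficients in $\mathcal A^2$. So derivatives falling on coefficients give remainders. By (4.10), the first two terms contribute

$$-N(\partial_x\theta)\partial_\tau\omega^x+[\omega,\partial_\tau Y]_1+\mathcal R.$$

The term containing $\partial_t^2\partial_x\zeta$ in $\partial_x\delta V\cdot\partial_\tau\eta$ gives the principal term of (4.8). All other contributions are remainders or have the form $[\omega,\partial_t\omega,Z^{\le2}(\omega^x,Y)]_1$. ∎

Note that no spatial derivative of $\omega^\tau$ occurs in (4.8) outside $\mathcal R$.

## 5. Solving the linearized equations

### Tangential estimates

Put $\Xi=\sigma\xi$, extended by zero. For pairs $v=(\Xi,h)$ define the Hilbert spaces

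$$\mathcal H=L^2(\Omega,x^{-\alpha}dy)\times L^2(\Sigma),$$

$$\mathcal V=\{v\in\mathcal H:\ \operatorname{div}\Xi\in L^2(\Omega,x^{1-\alpha}dy),\ h\in H^1(\Sigma)\}.$$

The divergence is taken in $\mathcal D'(\Sigma)$, so it has no surface term. Both weighted spaces embed in $L^1$, since $\alpha>0$. Hence $\int\Xi\cdot d\psi=-\int\psi\operatorname{div}\Xi$ for $\psi\in\mathcal A^1(\Omega)$. We use this identity to define weak solutions.

**Lemma 5.** Let $F\in\mathcal A^0_0(\Omega)$. Consider the system consisting of $L=F$, written as in (4.4), and (4.5). It has a unique flat weak solution $v\in C^\infty([0,T];\mathcal V)$. With tame bounds,

$$\xi\in x^{-(\alpha+1)/2}\mathcal A^0(\Omega),\qquad h\in\mathcal A^0(\Sigma),\qquad\partial h\in|x|^{-1/2}\mathcal A^0(\Sigma). \tag{5.1}$$

The solution vanishes on $[0,t_0]$ if the source does. The same statements hold for the single equation $-\partial_A(\mathfrak g^{AB}\partial_Bh)=[h,\partial h]_0+F$ with $F\in\mathcal A_0^0(\Sigma)$.

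*Proof.* We treat the system. For the single equation, omit $\Xi$.

*Weak form.* Testing with $v'=(\sigma\xi',h')\in\mathcal V$ gives

$$\frac d{dt}\big(\mathfrak a(v_t,v')+\mathfrak b(v,v')\big)-\mathfrak b(v',v_t)+\mathfrak c(v,v')+\mathfrak d(v_t,v')+(\mathfrak r_1+\mathfrak r_2)(v,v')=\langle F,v'\rangle, \tag{5.2}$$

where

$$\begin{aligned}
\mathfrak a(v,v')&=\int\sigma\Lambda(\xi,\xi')-\int\mathfrak g^{00}h\cdot h',\\
\mathfrak b(v,v')&=-\int\sigma cq\,u\cdot\xi'-\int\mathfrak g^{0i}\partial_ih\cdot h',\\
\mathfrak c(v,v')&=\int\sigma cNqq'+\int\mathfrak g^{ij}\partial_ih\cdot\partial_jh',\\
\mathfrak r_2(v,v')&=-\int\sigma\big((\mathcal E-P\mathcal E)\cdot\zeta\big)q'-\int\sigma\xi^iS\cdot\partial_ih'.
\end{aligned}$$

The forms $\mathfrak d$ and $\mathfrak r_1$ collect the bracketed terms of (4.4) and (4.5). Since $\sigma\simeq x^\alpha$, $c\simeq x$ and $|\mathcal E-P\mathcal E|\lesssim x$, the Cauchy–Schwarz inequality shows that

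- $\mathfrak a$ and $\mathfrak d$ are bounded on $\mathcal H\times\mathcal H$;
- $\mathfrak b$ and $\mathfrak r_1$ are bounded on $\mathcal V\times\mathcal H$;
- $\mathfrak r_2$ is bounded on $\mathcal H\times\mathcal V$, and $\mathfrak c$ on $\mathcal V\times\mathcal V$.

The same holds for their time derivatives. The forms $\mathfrak a$ and $\mathfrak c$ are symmetric, $\mathfrak a$ is coercive on $\mathcal H$, and $\mathfrak a+\mathfrak c$ is coercive on $\mathcal V$.

*Basic estimate.* Let $e(v)=\|v\|_{\mathcal V}+\|v_t\|_{\mathcal H}$, and allow a flat source $F_1+F_2$ with values in $\mathcal H^*+\mathcal V^*$. Expand the time derivative in (5.2) and take $v'=v_t$. The two terms $\mathfrak b(v_t,v_t)$ cancel, leaving

$$\tfrac12\tfrac d{dt}\big(\mathfrak a(v_t,v_t)+\mathfrak c(v,v)\big)=O(e(v)^2)+\langle F_1,v_t\rangle+\langle F_2,v_t\rangle-\mathfrak r_2(v,v_t).$$

Integrate the last two terms by parts in time and use $\|v(t)\|_{\mathcal H}\le\int_0^te(v)$. Gronwall's inequality gives

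$$e(v)(t)\le C\int_0^t\big(\|F_1\|_{\mathcal H^*}+\|\partial_tF_2\|_{\mathcal V^*}\big). \tag{5.3}$$

This proves uniqueness and the statement about $[0,t_0]$.

We also need a commutator bound. Replace the forms in (5.2) by any others with the same boundedness properties. The left side then splits as $F_1+F_2$, where $F_2$ consists of the terms $-\mathfrak b(\cdot,v_t)$, $\mathfrak c(v,\cdot)$ and $\mathfrak r_2(v,\cdot)$. We have

$$\|F_1\|_{\mathcal H^*}+\|\partial_tF_2\|_{\mathcal V^*}\lesssim e(v)+e(v_t), \tag{5.4}$$

with a constant linear in the norms of the forms and of their first time derivatives.

*Existence.* Solve (5.2) with zero data in an increasing sequence of finite-dimensional subspaces with dense union in $\mathcal V$. Differentiate in time and apply (5.3), (5.4) and Gronwall's inequality. Every time derivative is bounded uniformly in the dimension. A weak limit is a flat solution in $C^\infty([0,T];\mathcal V)$. This works for any smooth flat source with values in $\mathcal V^*$.

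*Tangential regularity.* Let $\phi_\lambda$ be a composition of flows of spatial fields $Z$, with small parameters $\lambda$. Pull back $\Xi$ as a vector density and the components of $h$ as scalars. This commutes with the divergence. It preserves $\mathcal H$ and $\mathcal V$, because $(x\circ\phi_\lambda)/x$ is smooth and positive.

In the variables $(\Xi,h)$, each coefficient in (5.2) is a fixed power of $x$ times an element of $\mathcal A^0$. Thus $\phi_\lambda^*v$ solves a problem of the form (5.2) whose forms and source depend smoothly on $(t,\lambda)$, in the norms above. The solution operators are bounded uniformly in $\lambda$. Taking difference quotients shows that $\phi_\lambda^*v$ is smooth in $\lambda$. So all Lie derivatives $Z^Iv$ lie in $C^\infty([0,T];\mathcal V)$ and solve the differentiated equations.

*Tame bounds.* Let $e_l=\sum_{|I|\le l}e(Z^Iv)$, and let $B_l$ be one plus the $l$-th norm of the $\mathcal A^0$ coefficients. Leibniz' rule, (5.3) and (5.4) give

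$$e_l(t)\le C_l\Big(|F|_l+\sum_{j=1}^lB_{j+1}\int_0^te_{l+1-j}\Big).$$

Keep $B_2$ bounded. Gronwall's inequality absorbs the term $j=1$. Interpolation gives

$$B_{j+1}B_{l+3-j}\lesssim B_{l+2},\qquad B_{j+1}|F|_{l+1-j}\lesssim|F|_l+B_{l+2}|F|_0.$$

By induction, $\sup e_l\lesssim|F|_l+B_{l+2}|F|_0$. Now (F4) gives the bounds for $\xi$ and $\partial h$ in (5.1), and integration in $x$ gives the bound for $h$. ∎

**Corollary 6.** At every admissible configuration, $D_GW:\mathcal A^2_0(\Sigma)\to\mathcal A^0_0(\Sigma)$ is bijective, with tame inverse.

*Proof.* The equation $D_GW\,k=F$ is a single equation as in Lemma 5. Its solution satisfies $Z^Ik\in H^1$. Since $\mathfrak g^{xx}$ is positive and Lipschitz, the equation gives $\partial_x^2k\in L^2$ across the boundary. By (5.1) it also gives $\partial_x^2k\in|x|^{-1/2}\mathcal A^0$. Integration yields $\partial k\in\mathcal A^0$, and the equation then yields $\partial_x^2k\in\mathcal A^0$. ∎

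### Normal regularity

**Proposition 7.** Suppose that the background satisfies $W=0$ and that $F\in\mathcal F_0$. Then the solution in Lemma 5 satisfies $\zeta=D\eta\,\xi\in\mathcal A_0^2(\Omega)$, with tame bounds.

*Proof.* The solution is smooth off the boundary, so we work in the collar with $x>0$.

*Step 1: boundedness.* Suppose that

$$\xi,\ \partial h\in x^{-\beta}\mathcal A^0,\qquad 0<\beta\le(\alpha+1)/2. \tag{5.5}$$

By (5.1) this holds for $\beta=(\alpha+1)/2$. We show that it holds with $\beta'=\max(\beta-\frac12,0)$ in place of $\beta$. Note that $\beta'\le\alpha/2<\alpha$.

Since $xq=[Z^{\le1}\xi]_0$, the normal component of (4.4) gives $\partial_x\psi\in x^{-\beta}\mathcal A^0$. Integrating from the inner edge of the collar gives $\psi\in x^{-\beta'}\mathcal A^0$. Since $\psi=cNq+x[\xi,\xi_t]_0$, also $xq\in x^{-\beta'}\mathcal A^0$.

Include the smooth Jacobian of the collar coordinates in $\sigma$. Then

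$$\partial_x(\sigma\xi^x)=\sigma q-\partial_\tau(\sigma\xi^\tau)\in x^{\alpha-1-\beta'}\mathcal A^0.$$

The right side is integrable in $x$, so $\sigma\xi^x$ has a limit at $x=0$. This limit is zero because $\operatorname{div}\Xi$ has no surface term. Integrating from $0$ gives $\xi^x\in x^{-\beta'}\mathcal A^0$.

Equation (4.5) gives

$$\partial_x^2h\in x^{\alpha-1-\beta'}\mathcal A^0+x^{-\beta}\mathcal A^0.$$

Integrating from the inner edge gives $\partial_xh\in x^{-\beta'}\mathcal A^0$. The other first derivatives of $h$ are already in $\mathcal A^0$.

The tangential components of (4.4) now form an ODE in $t$ for $(\xi^\tau)$. Its principal matrix $(\Lambda_{\tau\tau'})$ is positive, its coefficients are in $\mathcal A^0$, and its source is in $x^{-\beta'}\mathcal A^0$. By (F3), $\xi^\tau\in x^{-\beta'}\mathcal A^0$.

After at most $\alpha+2$ repetitions, $\xi,\partial h\in\mathcal A^0$. With $k=h+K\cdot\zeta$, we obtain $\zeta,k,Y\in\mathcal A^0$.

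*Step 2: two normal derivatives.* Suppose that $\zeta,k,Y\in\mathcal A^j$, where $j=0$ or $1$. By (4.7),

$$r:=n^{-1}\partial_x(nc\,\omega^x)\in\mathcal A^j.$$

Since $x\omega^x$ is bounded, $nc\,\omega^x=O(x^\alpha)$ vanishes at the boundary. Thus

$$\omega^x=\frac1{nc}\int_0^xnr\,dx\in\mathcal A^j$$

by (F2). Next, $\partial_xF_\tau\in\mathcal A^1$ by the definition of $\mathcal F$. So (4.8) is an ODE in $t$ for $(\omega^\tau)$ with source in $\mathcal A^j$, and (F3) gives $\omega^\tau\in\mathcal A^j$. Hence $\zeta,k\in\mathcal A^{j+1}$.

Apply this with $j=0$. By Lemma 3, $\delta W=0$ inside $\Omega$. Then (4.6) gives $\partial_xY\in\mathcal A^0$, so $Y\in\mathcal A^1$. Applying the argument with $j=1$ gives $\zeta\in\mathcal A^2$.

The proof consists of products, $Z$-derivatives, integrations in $x$ and uses of (F3). Their number depends only on $\alpha$, and each preserves flatness and tame bounds. ∎

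## 6. Proof of Theorem 1

Let $\mathsf e:\mathcal A^2(\Omega)\to\mathcal A^2(\Sigma)$ extend a function by its first-order Taylor polynomial in $x$, cut off in the collar. Let $\chi_\varepsilon(t)=\chi(t/\varepsilon)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For any flat $v$, we have $\chi_\varepsilon v\to0$ in every norm as $\varepsilon\to0$.

### (a) Existence

Let $(\eta_*,G_*)$ be an admissible configuration with the given Taylor series.

*Step 1: arrange $W=0$.* By Corollary 6 and Nash–Moser, the map $k\mapsto W(\eta_*,G_*+k)$ from $\mathcal A_0^2$ to $\mathcal A^0_0$ is locally invertible at $0$. For small $\varepsilon$ its image contains $(1-\chi_\varepsilon)W(\eta_*,G_*)$. After changing $G_*$ by a flat function and shrinking $T$, we may therefore assume $W(\eta_*,G_*)=0$.

*Step 2: eliminate the metric.* For $z\in\mathcal A^2_0(\Omega)$ and $k\in\mathcal A^2_0(\Sigma)$, put

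$$\Psi(z,k)=\big(z,\ W(\eta_*+\mathsf ez,G_*+k)\big).$$

Its derivative is triangular, with tame inverse by Corollary 6. So $\Psi$ is locally invertible at $0$. We obtain a smooth tame map $z\mapsto G[z]\in G_*+\mathcal A_0^2$ with $W(\eta_*+\mathsf ez,G[z])=0$.

*Step 3: solve the Euler equation.* With $\eta=\eta_*+\mathsf ez$, define the smooth tame map

$$\Phi(z)=M_\eta E(\eta,G[z])\in\mathcal F_0.$$

By (4.3), inverting $D\Phi(z)$ amounts to solving

$$L(\zeta,DG[z]\zeta)=F,\qquad F\in\mathcal F_0,\quad\zeta\in\mathcal A_0^2(\Omega). \tag{6.1}$$

Suppose $\zeta$ solves (6.1). Then $\xi$, $\psi$ and $\tilde h=DG[z]\zeta-K\cdot\mathsf e\zeta$ belong to $\mathcal A^1$. Also $\sigma\xi$ has zero trace and $\operatorname{div}(\sigma\xi)\in x^{\alpha-1}\mathcal A^0$. Hence $(\sigma\xi,\tilde h)\in C^\infty([0,T];\mathcal V)$, and by Lemma 3 it is the weak solution of Lemma 5. So $\zeta$ is unique.

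Conversely, take the solution $(\sigma\xi,h)$ of Lemma 5. Proposition 7 gives $\zeta\in\mathcal A_0^2(\Omega)$, so $\tilde h$ is defined. Both $h$ and $\tilde h$ solve (4.5) with the same $\xi$. They coincide by uniqueness for the single wave equation. Thus $\zeta$ solves (6.1), with tame bounds.

By Nash–Moser, $\Phi$ is locally invertible at $0$. For small $\varepsilon$ there is $z$ with $\Phi(z)=(1-\chi_\varepsilon)\Phi(0)$. Since $M_\eta$ is invertible at each fixed time, $E=0$ and $W=0$ on $[0,\varepsilon]$.

### (b) Uniqueness

By continuity and time translation, it suffices to prove agreement for a short time. Call the solutions $(\eta_*,G_*)$ and $(\eta',G')$, and put $z=(\eta'-\eta_*)|_\Omega$.

Replace $\eta'$ outside $\Omega$ so that $\eta'=\eta_*+\mathsf ez$, keeping $g'$ fixed. By (F5) this gives an admissible solution for a short time. The recursion for time derivatives then shows that $z$ and $k=G'-G_*$ are flat.

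Construct $\Psi$ and $\Phi$ at $(\eta_*,G_*)$, so that $\Phi(0)=0$. For small $\varepsilon$, the point $(\chi_\varepsilon z,\chi_\varepsilon k)$ lies in the neighbourhood where $\Psi$ is invertible. Its image is $(\chi_\varepsilon z,r)$, with $r$ small and $r=0$ on $[0,\varepsilon]$.

By the statement about $[0,t_0]$ in Lemma 5, $\partial_\lambda\Psi^{-1}(\chi_\varepsilon z,\lambda r)$ vanishes on $[0,\varepsilon]$ for $0\le\lambda\le1$. Hence $G[\chi_\varepsilon z]=G'$ there, and so $\Phi(\chi_\varepsilon z)=0$ there. The same argument applied to $\Phi^{-1}(\lambda\Phi(\chi_\varepsilon z))$ gives $z=0$ on $[0,\varepsilon]$.

Finally, repeat the first argument with $\varepsilon/2$. Now $\chi_{\varepsilon/2}z=0$, so $G'=G[0]=G_*$ on $[0,\varepsilon/2]$.

### (c) Continuous dependence

The Taylor series map is a continuous surjection of Fréchet spaces, hence open. So the formal solutions lift to configurations $(\eta_l,G_l)$ on $[0,T]$ converging to the given solution. They are admissible for large $l$, and their flat residuals tend to zero.

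Run Steps 1–3 in the spaces of convergent sequences, with norms $\sup_l|\cdot|_j$. These spaces are tame: in (F6), replace $L^\infty$ by the Banach space of convergent sequences in $L^\infty$. The maps and linear inverses act componentwise, with uniform tame bounds.

In place of the time cutoff, replace the residuals with index $l>l_0$ by zero. As $l_0\to\infty$, this change tends to zero in every norm. We obtain exact solutions on all of $[0,T]$ for large $l$, and the corrections form convergent sequences. Their limits are small corrections that preserve the limiting equations, so they vanish by local injectivity.

### (d) Einstein's equations

The tensor $\mathbf T$ is continuous, vanishes at the boundary, and has derivatives of size $O(x^{\alpha-1})$. So $E=0$ gives $\nabla^\mu\mathbf T_{\mu\nu}=0$ in distributions across the boundary.

The contracted Bianchi identity holds in distributions for $C^{1,1}$ metrics, by mollification. Together with $W=0$ it gives

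$$\nabla^\mu\big(\nabla_\mu H_\nu+\nabla_\nu H_\mu-g_{\mu\nu}\nabla^\lambda H_\lambda\big)=0. \tag{6.2}$$

The second derivatives in the last two terms cancel. So (6.2) is a linear wave system with Lipschitz principal coefficients and bounded lower-order coefficients.

As usual, the constraints and $H=0$ imply $\partial_tH=0$ initially on $O$. Since $H\circ X\in\mathcal A^1$, the local energy estimate applies. It gives $H=0$ in the domain of dependence of $O$, where (1.1) therefore holds. The regularity statements follow from the definition of $\mathcal A^2$ and (F1). The boundary is timelike because the velocity is tangent to it. ∎

## 7. Proof of Theorem 2

In Steps 1–3 we work with formal power series in $t$ whose coefficients are germs at $\partial\Omega$. Membership in a space is understood coefficientwise, and $x^\infty\mathcal A^0=\bigcap_\beta x^\beta\mathcal A^0$.

*Step 1: a smooth first approximation.* Let $(\bar g^0,\bar k^0)$ be the smooth parts in (2.5). Let $g^0$ be the formal solution of the reduced vacuum equations with these data, initial lapse $1$, initial shift $0$, and $H|_{t=0}=0$. The vacuum constraints hold for $x\le0$. By the Bianchi identity, all Taylor coefficients of $H[g^0]$ vanish there.

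Choose smooth fluid data with the same boundary values of $s/x$, $m$ and $v$ as the given ones. Solve $E(\eta^0,g^0\circ X^0)=0$ recursively for $x\ge0$, with $\eta^0|_{t=0}=y$. The coefficients are smooth up to $x=0$, since the equation is smooth in $s$. Extend them smoothly to $x<0$ and put $G^0=g^0\circ X^0$. Then, with $\beta=\alpha$,

$$W\in x_+^\beta\mathcal A^0,\qquad E_x\in x^{\beta+1}\mathcal A^0,\qquad E_\tau\in x^{\beta+2}\mathcal A^0. \tag{7.1}$$

*Step 2: improving the order.* Suppose (7.1) holds for some $\beta\ge\alpha$. Then $P\mathcal E=0$, so $L=\delta E$. Define $Y$ and $\omega^x$ by integrating from $x=0$:

$$\hat g^{xx}\partial_xY=-W,\qquad \frac Nn\partial_x(nc\,\omega^x)=E_x-\ell\cdot Y.$$

Define $\omega^\tau$ by the ODE (4.8), with left side $-\partial_xE_\tau$, with $\mathcal R$ omitted, and with zero initial data. Then $Y,\omega\in x^{\beta+1}\mathcal A^0$. Put

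$$\zeta=\int_0^x\omega^i\partial_i\eta\,dx,\qquad k=\int_0^x(Y+K\cdot\partial_x\zeta)\,dx,$$

extended by zero to $x<0$. Both belong to $x_+^{\beta+2}\mathcal A^0$.

By Lemma 4,

$$W+\delta W\in x_+^{\beta+1}\mathcal A^0,\qquad E_x+\delta E_x,\ \ \partial_x(E_\tau+\delta E_\tau)\in x^{\beta+2}\mathcal A^0.$$

Since $E_\tau+\delta E_\tau$ has zero trace, it lies in $x^{\beta+3}\mathcal A^0$. The nonlinear errors are as follows.

- $W$ is affine in second derivatives, so its error is in $x_+^{2\beta+1}\mathcal A^0$.
- $E_x$ depends smoothly on $Z^{\le1}\partial^{\le1}(\eta,G)$, so its error is in $x^{2\beta+2}\mathcal A^0$.
- $E_\tau$ contains normal derivatives only through $\theta$, which carries a factor $x$. Its error is in $x^{2\beta+3}\mathcal A^0$.

Thus $(\eta+\zeta,G+k)$ satisfies (7.1) with $\beta+1$ in place of $\beta$.

Iterate, and sum the corrections asymptotically with shrinking cutoffs in $x$, separately for each power of $t$. We obtain $(\eta',G')$ with

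$$(\eta'-\eta^0,\ G'-G^0)\in x_+^{\alpha+2}\mathcal A^0,\qquad E,W\in x_+^\infty\mathcal A^0.$$

*Step 3: the gauge condition.* Regard $H$ as a function of $(t,y)$. By construction, $H\in x_+^{\alpha+1}\mathcal A^0$. Equation (6.2) holds modulo $x^\infty\mathcal A^0$ and reads

$$\hat g^{xx}\partial_x^2H=[Z^{\le1}\partial^{\le1}H]_0.$$

If $H\in x^\beta\mathcal A^0$ with $\beta>1$, two integrations from $x=0$ give $H\in x^{\beta+1}\mathcal A^0$. Hence $H\in x_+^\infty\mathcal A^0$, and the induced data $(\bar g',\bar k',n',m',v')$ satisfy (2.4) modulo $x_+^\infty\mathcal A^0$.

Using (F5), relabel the particles so that $\eta'|_{t=0}=y$. Then

$$\bar g'-\bar g\in x_+^{\alpha+2}\mathcal A^0,\qquad \bar k'-\bar k\in x_+^{\alpha+1}\mathcal A^0.$$

The boundary values of $s/x$, $m$ and $v$ are unchanged, so

$$\mathcal C(\bar g',\bar k')-\mathcal C(\bar g,\bar k)=O(x^{\alpha+1}). \tag{7.2}$$

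*Step 4: gluing.* Choose a cutoff $0\le\chi(x)\le1$, equal to $1$ near $\{x\le0\}$ and to $0$ for $x\ge\varepsilon$, with $|x\chi'|+|x^2\chi''|\le\varepsilon$. A slowly varying function of $\log x$ does this. Set

$$(\bar g'',\bar k'',m'')=(1-\chi)(\bar g,\bar k,m)+\chi(\bar g',\bar k',m').$$

The map $\mathcal C$ is affine in $(\partial^2\bar g,\partial\bar k)$. Terms where a derivative falls on $\chi$ are $O(\varepsilon x^\alpha)$, and all lower-order differences are $O(x^{\alpha+1})$. With (7.2), this gives

$$\mathcal C(\bar g'',\bar k'')-\mathcal C(\bar g,\bar k)=O(\varepsilon x^\alpha)\qquad(0<x<\varepsilon).$$

Write $(\varrho,\mathfrak j)$ for the right side of (2.4). The map $(s,v)\mapsto(\varrho^{1/\alpha},\mathfrak j/\varrho)$ is a smooth local diffeomorphism near $s=0$. Indeed, its first component is $s$ times a positive smooth function, and its second equals $v^\flat$ at $s=0$.

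We can therefore define $(s'',v'')$ in the collar by requiring (2.4) to hold exactly. Since $\varrho\simeq x^\alpha$, the changes in $s/x$ and $v$ are $O(\varepsilon)$. Where $\chi=1$, the new fluid variables differ from the primed ones by $x^\infty\mathcal A^0$.

Use $\chi$ to interpolate the primed lapse and shift with $(1,0)$, and determine $\partial_tg_{0\mu}$ from $H=0$. By Step 3, the resulting Cauchy data differ from the primed ones near $\partial\Omega$ by $x_+^\infty\mathcal A^0$.

Outside $\Omega$, choose the time derivatives of $\eta$ to be those of $\eta^0$ near the boundary, and extend them smoothly with $\partial_tX$ timelike. The recursion for time derivatives involves only derivatives and smooth functions of the unknowns, with conormal coefficients. So it preserves agreement modulo $x_+^\infty\mathcal A^0$. Every time derivative thus lies in $\mathcal A^2$ near $\partial\Omega$ and is smooth elsewhere. The new data are compatible. ∎

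## References

1. H.-L. Li, L.-S. Mai, P. Marcati, *Non-relativistic limit analysis of the Chandrasekhar–Thorne relativistic Euler equations with physical vacuum*, arXiv:1808.05856.
2. M. M. Disconzi, *Recent developments in mathematical aspects of relativistic fluids*, arXiv:2308.09844.
3. M. M. Disconzi, M. Ifrim, D. Tataru, *The relativistic Euler equations with a physical vacuum boundary: Hadamard local well-posedness, rough solutions, and continuation criterion*, arXiv:2007.05787.
4. J. Jang, P. G. LeFloch, N. Masmoudi, *Lagrangian formulation and a priori estimates for relativistic fluid flows with vacuum*, J. Differential Equations 260 (2016).
5. M. Hadžić, S. Shkoller, J. Speck, *A priori estimates for solutions to the relativistic Euler equations with a moving vacuum boundary*, arXiv:1511.07467.
6. A. D. Rendall, *The initial value problem for a class of general relativistic fluid bodies*, J. Math. Phys. 33 (1992).
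7. U. Brauer, L. Karp, *Local existence of solutions of self gravitating relativistic perfect fluids*, Comm. Math. Phys. 325 (2014).
8. T. Makino, *On spherically symmetric solutions of the Einstein–Euler equations*, arXiv:1410.1234.
9. M. M. Disconzi (joint work with J. Speck), *The Einstein–Euler system with a physical vacuum boundary in spherical symmetry*, seminar, CMSA, Harvard, November 2024.
10. S. Miao, S. Shahshahani, *Well-posedness for the free boundary hard phase model in general relativity*, arXiv:2112.05285.
11. Z. Hao, W. Huo, S. Miao, *Well-posedness for the free boundary barotropic fluid model in general relativity*, arXiv:2410.01616.
12. L. Andersson, T. A. Oliynyk, B. G. Schmidt, *Dynamical compact elastic bodies in general relativity*, Arch. Ration. Mech. Anal. 220 (2016).
13. D. Coutand, S. Shkoller, *Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum*, Arch. Ration. Mech. Anal. 206 (2012).
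14. T. Luo, Z. Xin, H. Zeng, *Well-posedness for the motion of physical vacuum of the three-dimensional compressible Euler equations with or without self-gravitation*, Arch. Ration. Mech. Anal. 213 (2014).
15. S. Alinhac, *Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels*, Comm. Partial Differential Equations 14 (1989).
16. H. Lindblad, *Well posedness for the motion of a compressible liquid with free surface boundary*, Comm. Math. Phys. 260 (2005).
17. R. S. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982).
18. Y. Trakhinin, *Local existence for the free boundary problem for the non-relativistic and relativistic compressible Euler equations with a vacuum boundary condition*, arXiv:0810.2612.
19. R. Zhong, *The Israel–Stewart equations with a physical vacuum boundary*, arXiv:2610.26533.
20. J. L. Friedman, B. F. Schutz, *On the stability of relativistic systems*, Astrophys. J. 200 (1975).
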